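# Deterministic Truthful Combinatorial Auctions with a Polylogarithmic Approximation Guarantee

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic truthful combinatorial auction for $n$ subadditive bidders and $m$ items that uses polynomial communication and approximates the optimal welfare within a factor of $\mathrm{polylog}(mn)$. The best published guarantee for such mechanisms is $O(\sqrt{m/\log m})$, even for submodular bidders, and VCG-based mechanisms cannot improve it by more than logarithmic factors.

In our mechanism the bidders elect the random seed of a posted-price auction. The election has two properties. Only a few voters object to the winner, and changing a constant number of ballots can produce only a few different winners.

## 1 Introduction

In a combinatorial auction, a seller divides a set $M$ of $m$ items among $n$ bidders. Bidder $i$ has a private valuation $v_i:2^M\to\mathbb R_+$, and the seller wants disjoint bundles $S_1,\dots,S_n$ of large *welfare* $\sum_i v_i(S_i)$. Valuations are too long to transmit, so the seller should use only polynomial communication. Bidders act in their own interest, so the protocol should also be *truthful*.

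Either requirement alone is understood. The VCG mechanism is truthful and optimal, but needs exponential communication. Without incentives, polynomial communication gives a $2$-approximation for subadditive bidders [Fei09]. Assadi, Khandeparkar, Saxena and Weinberg [AKSW20] proved that imposing both requirements has a cost: for two XOS bidders, deterministic truthful mechanisms are worse than algorithms by a small constant factor. This paper concerns how large that cost can be.

**The $\sqrt m$ Barrier.** Dobzinski, Nisan and Schapira [DNS05] gave a deterministic truthful $O(\sqrt m)$-approximation for subadditive bidders. Qiu and Weinberg [QW24] improved it to $O(\sqrt{m/\log m})$, and no better bound has been published for XOS or submodular bidders (see [Qiu26, RS26]). A polynomial loss is unavoidable for VCG-based mechanisms [QW24], for truthful mechanisms that use value queries [DV16], and for deterministic dominant-strategy protocols [Qiu26]. One might therefore expect the separation of [AKSW20] to grow to $m^{\Omega(1)}$ with polynomially many bidders. It does not.

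> **Main Result (Informal).** There is a deterministic truthful mechanism for subadditive bidders that uses polynomial communication and guarantees a $\mathrm{polylog}(mn)$-approximation.

The ratio is $\mathrm{polylog}(m)$ whenever $n$ is at most quasi-polynomial in $m$. Truthfulness means ex-post Nash, as in [AKSW20]. The theorem bounds communication and not running time. The exponent of the logarithm is very large, and we have not tried to reduce it.

**Brief Overview of Approach: Electing the Randomness.** Randomized mechanisms can split bidders and items at random and post a different price in each part. A deterministic mechanism has to choose the split from the reports. Each bidder then sees a slightly different choice, because his menu cannot depend on his own report. We show that the choice can be made so that very few splits are ever in contention. All of them can then be run at once, on nearly disjoint sets of items. The rest of the construction connects these markets to an auction for the highest bidder.

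### 1.1 Related Work

**Communication lower bounds.** The separation in [AKSW20] uses Dobzinski's taxation framework [Dob16]. Ron, Thomas, Weinberg and Zhang [RTWZ24] obtain a separation beyond two bidders. Both gaps are constant. The polynomial lower bounds of [DRV22, Qiu26] require honest play to be optimal even against opponents who follow no valuation at all. We do not claim that property.

**Randomized mechanisms.** Universally truthful mechanisms reached a polylogarithmic ratio in [DNS06]. The current bounds are $O(\log\log m)$ for XOS bidders [RS26] and $O((\log\log m)^3)$ for subadditive bidders [AKS21].

**Earlier ideas that we use.** Fixed-price auctions and their analysis through supporting prices come from [DNS06, Dob07]. The aim of making bid-independent views agree comes from consensus estimates [GH03]. Aggarwal et al. [AFG+11] derandomize digital-goods auctions by hat guessing, and our captain rule is a robust form of the familiar modular-sum hat strategy. Mirzakhani and Vondrák [MV16] showed that a Sperner labeling of a lattice simplex can use few labels on every cell $\{b+e_i\}_i$. That phenomenon suggested our election lemma. Our seeds are built by the usual counting argument for samplers (cf. [Zuc97]).

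### 1.2 Roadmap

Section 2 states the theorem and Section 3 sketches the proof. Section 4 develops the tools. Section 5 defines the mechanism and proves that it is feasible and truthful, and Section 6 bounds its welfare. Appendix A contains four routine proofs.

## 2 Problem Statement and Main Result

Let $N$ be the set of bidders. Valuations are monotone, with $v(\emptyset)=0$ and $v(S\cup T)\le v(S)+v(T)$. This class contains all XOS and all submodular valuations. Values are integers of at most $B$ bits, and $\mathsf{opt}$ denotes the optimal welfare.

A *mechanism* is a deterministic protocol between the seller and the bidders that ends with disjoint bundles and payments. It is *truthful* if, whatever valuations the others follow, no bidder increases his value minus his payment by following a valuation other than his own.

**Menus.** An *offer* is an ordered list of bundles together with one price. A bidder's *pick* from an offer is its first most valuable bundle. He *affords* the offer if his pick is worth at least the price.

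We give each bidder a menu of offers, each labeled *major* or *minor*. If he affords some offer, he buys one of maximum utility. Ties go to major offers, and then follow a fixed order. This defines a truthful mechanism provided that no bidder's menu depends on his own report and the purchased bundles are always disjoint.

### 2.1 Formal Statement of Our Main Result

**Theorem 2.1.** *There is an absolute constant $C$ such that, for all $m$ and $n$, there is a deterministic truthful mechanism for $n$ subadditive bidders and $m$ items that communicates $\mathrm{poly}(m,n,B)$ bits and always achieves welfare at least*
$$\mathsf{opt}\,/\,(\log_2 2mn)^{C}.$$
*The mechanism is individually rational and its payments are nonnegative.*

## 3 Detailed Proof Sketch

### 3.1 Electing a Seed

Suppose first that the welfare is spread over many bidders. A *seed* assigns a sparse pseudorandom set of bidders and items to each candidate price. There is a polylogarithmic family of seeds in which almost every seed works for any given spread-out solution.

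Disjoint intervals of bidders act as *voters*. Each finds a good solution among its own members and lists the seeds that fail for it. One bidder affects only a constant number of ballots.

We choose the seed bit by bit, by the method of conditional expectations. Consecutive bits are decided by different committees, which have almost the same composition. A changed ballot disturbs few committees, so nearby ballot boxes elect few seeds.

### 3.2 Agreeing on What Is for Sale

A market that uses one seed gives up the items of every other seed in contention. Its customers must agree exactly on which seeds these are, since a difference of one item can change every later purchase.

We therefore confine each market to an interval of bidders that has little influence on the election. Its list of seeds is computed from the bidders outside the interval.

### 3.3 A Few Large Bidders

When one bidder dominates, he should be offered all the items. The difficulty is the transition between the two regimes. The markets must close when he *might* buy everything, yet he may decline. A large bidder who barely affords an expensive offer may also prefer a very cheap one. The cheap offers are the minor ones.

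To cover the transition, a seed also cuts the items into *cells*, each of which matters little to the voters. Large bidders queue for one cell at a moderate price. A bidder receives minor offers only if he would head this queue. So a very large bidder who has a minor offer also has a bargain. The thresholds are tilted so that the other large bidders lose their minor offers before the small bidders do.

### 3.4 Ties on a Single Item

Many bidders may tie on one indivisible item, and then there is no bargain to offer. We arrange that at most one of the two highest single-item bidders has minor offers. If he prefers such an offer, the other bidder gets the item.

For this, the second bidder must be able to predict the first bidder's choice. When he cannot, either a potential function keeps the minor markets open, or there are many distinct valuable items and one of them is sold.

## 4 Technical Preliminaries

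Let $\ell=\lceil\log_2 2mn\rceil$. We assume that $\ell$ exceeds a large absolute constant, since otherwise a second-price auction for $M$ proves the theorem. Set
$$h_1=\ell^3,\quad h_2=\ell^4,\quad h=\ell^5,\quad R=\ell^{55},\quad A=\ell^{150},\quad \zeta=A^{-27},\quad Q=A^{28},\quad D=Q^7 .$$
Let $K$ be the least power of two that is at least $Q^{40}$, and let $\eta=K^{-25}$. A *scale* is an integer power of $K$. Two numbers are *within* $K^k$ if their ratio lies in $[K^{-k},K^k]$.

We add $2h$ dummy bidders who value every nonempty set at $2^{-2\ell}$. Bidders occupy positions in $[2^\ell]$, and *dyadic intervals* are the nodes of the complete binary tree on these positions.

### 4.1 Rankings and Notation

The *grid* consists of $0$ and the numbers $k2^e$ with $k,e\in\mathbb Z$ and $K^{25}\le k<2K^{25}$. All prices will be positive grid points.

Let $e_i$ be the first most valuable single item of bidder $i$, his *favorite*. Let $x_i$ and $\sigma_i$ be $v_i(M)$ and $v_i(\{e_i\})$, rounded down to the grid. We rank bidders by $x$ and also by $\sigma$, breaking ties by position. "The top $k$" refers to the $x$-ranking. The *entry price* of $j$ over $i$ in a ranking is the least grid value with which $j$ would outrank $i$.

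For $I\subseteq N$ we use the following notation.

- $x^{(k)}(I)$ is the $k$-th largest $x$-value in $I$, and $\nu(I)=x^{(1)}(I)$.
- $\sigma'(I)$ is the largest $\sigma$-value in $I$ after the top bidder is removed.
- $L(I)$ is $I$ without its top $h$.
- The *representatives* of $I$ are found by scanning $I$ in $\sigma$-order and keeping each bidder whose favorite has not yet appeared, up to a limit of $R$ bidders. An item is *new for $I$* if it is not the favorite of a representative.

Let $\mathrm{LP}(I)$ be the value of the configuration LP. It maximizes $\sum_{i\in I,S}w_{i,S}v_i(S)$ over $w\ge0$, subject to total weight at most $1$ on each bidder and on each item. It is monotone and subadditive in $I$. An optimal solution of polynomial support can be found deterministically with polynomially many demand and value queries [NS06, BN09]. Define
$$W(I)=\mathrm{LP}(L(I))/K^{50},\qquad Z(I)=\max\{W(I),\nu(I)\},$$
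$$Y(I)=\text{the least scale}\ \ge\max\{W(I),x^{(h+1)}(I)\},$$
$$\Psi(I)=W(I)+K^{-22}\Big(\sum_{k\le h+1}x^{(k)}(I)+\sum_{i\text{ a representative of }I}\sigma_i\Big).$$
We omit the argument when $I=N$. Note that $\mathsf{opt}\le K^{50}W+2h\nu\le K^{51}Z$.

Write $N_j=N-j$. The *view* of $j$ is obtained by treating $x_j$ as infinite. Let $Y_j$ be the value of $Y$ in this view. It does not depend on $v_j$.

**Observation 4.1.**

1. *The quantities $x^{(k)},\sigma',W,Y,Z,\Psi$ are monotone in $I$, as is the $\sigma$-value of the $k$-th representative. Also $W(I)\le\Psi(I)\le W(I)+\nu(I)/K^{21}$.*
2. *Deleting one bidder lowers $W(I)$ by at most $2x^{(h+1)}(I)/K^{50}$.*
3. *A representative remains one when other bidders are deleted. Deleting non-representatives does not change the representatives.*
4. *With $y=\max\{W(N_j),x^{(h)}(N_j)\}$, we have $\max\{y,Y/K\}\le Y_j\le 2Ky$. If $x_j>\min\{Y,Y_j\}$, then $j$ is in the top $h$ and $Y_j=Y$.*

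*Proof.* Parts 1 and 3 follow from the definitions. For part 2, a deletion removes one bidder from $L(I)$. For part 4, the view of $j$ leaves $L(N)$ unchanged if $j$ is in the top $h$. Otherwise it replaces $j$ in $L(N)$ by the bidder of rank $h$. In both cases the resulting set is $L(N_j)$ together with the bidder of rank $h$ in $N_j$. ∎

### 4.2 Packs and Seeds

A set $S$ is *supported at $\pi$* for bidder $i$ if $v_i(S')\ge\pi|S'|$ for all $S'\subseteq S$. Lemmas 4.2–4.4 are proved in Appendix A.

**Lemma 4.2** (cf. [Dob07]). *If $v_i(T)>0$, then some $S\subseteq T$ is supported at a power of two $\pi$ with $\pi|S|\ge v_i(T)/(4\ell)$.*

**Lemma 4.3.** *Let $\mathrm{LP}(I)>0$. A deterministic polynomial-communication protocol among $I$ finds powers of two $\pi,q_0$ and $s$ bidders with disjoint sets of $q_0$ items, each supported at $\pi$, such that $\pi sq_0\ge \mathrm{LP}(I)/\ell^4$.*

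A *pack* is a nonempty set of *tuples*. Either all its tuples are single items, or all are bidder–item pairs. It is *$s$-spread* if every bidder and every item lies in at most a $1/s$ fraction of its tuples.

A *seed* gives each bidder and each item at most one *slot*, and partitions the items into $D$ numbered *cells*. There are four *star slots* and $Q^2$ *market slots*. In a random seed all choices are independent and cells are uniform. Each star slot has probability $p_1$ and each market slot has probability $p_2$. We use two levels of precision:
$$(p_1,\varepsilon_1,s_1)=(\ell^{-2},\ell^{-12},\ell^{51}),\qquad (p_2,\varepsilon_2,s_2)=(Q^{-3},Q^{-7},Q^{29}).$$

The *tests* of a seed are the following properties of a tuple: all its elements have a given slot; some element has a slot; its item lies in a given cell. Write $\Pr[E]$ for the probability of test $E$ under a random seed, and $w(E)$ for the fraction of a pack that passes it.

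Fix a sequence $\Lambda$ of seeds. A seed is *$\varepsilon$-good* for a pack if
$$|w(E\cap E')-\Pr[E]\,w(E')|\le\varepsilon$$
whenever $E$ is one of its tests and $E'$ is a test of an earlier seed or the trivial test.

**Lemma 4.4.** *For every length at most $Q^{21}$ there is a sequence $\Lambda$ of that length such that, for $k=1,2$, every $s_k$-spread pack has at most $Q^{15}$ seeds that are not $\varepsilon_k$-good for it.*

**Corollary 4.5.** *Let $\mathcal Z$ be a set of at most $\ell$ seeds, all $\varepsilon_k$-good for an $s_k$-spread pack. Take the tuples that lie in a given slot of probability $p_k$ under some $\lambda\in\mathcal Z$. Discard a tuple if one of its elements has a slot under another seed of $\mathcal Z$, or if its item lies in one of $\ell^7$ given cells of these seeds, or if its item is one of $\varepsilon_ks_k$ given items. At least a $p_k^2/2$ fraction of the pack survives.*

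*Proof.* Let $E$ be the slot test, so $\Pr[E]\ge p_k^2$ and $w(E)\ge\Pr[E]-\varepsilon_k$. Tests of two different good seeds satisfy $w(E\cap E')\le\Pr[E]\Pr[E']+2\varepsilon_k$. A random seed gives some element of a tuple a slot with probability at most $10/\ell^2$. So the three kinds of discard cost at most
$$\ell\,(10\Pr[E]/\ell^2+2\varepsilon_k)+2\ell^7\varepsilon_k+\varepsilon_k=o(\Pr[E]).\qquad∎$$

### 4.3 Key Technical Lemma: A Stable Election

A *ballot* is a set of seeds, to be read as objections. A *box* is a multiset of ballots. The *distance* between two multisets is the number of insertions and deletions needed to turn one into the other. Given an election rule, $\mathrm{Ball}_k(\mathcal B)$ is the set of winners of the boxes within distance $k$ of $\mathcal B$.

**Lemma 4.6.** *For every constant $r$ and all large $\ell$, there are a number of seeds in $[Q^{20},Q^{21}]$ and an election rule with the following property. If the ballots of $\mathcal B$ have total size at most $Q^{20}$, then $|\mathrm{Ball}_{2r}(\mathcal B)|\le\sqrt\ell$, and each seed in this ball appears on at most $\ell$ ballots of $\mathcal B$.*

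*Proof.* Let $d$ be a large constant. Identify the seeds with strings of $k$ blocks of $d$ bits, where $Q^{20}\le2^{dk}\le Q^{21}$. Thus $k=O(\log\ell)$.

For a prefix $w$ and a ballot $\beta$, let $\phi_\beta(w)$ be the fraction of the completions of $w$ that lie in $\beta$. Put $\Phi(w)=\sum_\beta\phi_\beta(w)$.

*The rule.* Suppose the blocks chosen so far form $w$. The *type* of $\beta$ is the vector $(\phi_\beta(wz))_{z\in\{0,1\}^d}$, with nonzero entries rounded up to powers of $1+1/k$. There are at most $T=(O(dk^2))^{2^d}=(\log\ell)^{O(1)}$ types. Let $n_\gamma$ be the number of ballots of type $\gamma$, and define
$$f=\sum_\gamma n_\gamma\,\gamma,\qquad f_i=d\sum_\gamma\Big\lfloor\frac{n_\gamma+i}{d}\Big\rfloor\gamma\quad(i=0,\dots,d-1).$$
These are functions on $\{0,1\}^d$, and $f_i$ plays the role of the $i$-th committee. Choose the bits of the next block in order. Bit $i$ minimizes the average of $f_i$ over the remaining bits of the block, with ties going to $0$.

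*Few objections.* We have $|f_i-f|\le dT$ pointwise. So each bit raises the conditional average of $f$ by at most $2dT$, and the chosen block $z$ satisfies
$$\Phi(wz)\le f(z)\le(1+1/k)\Phi(w)+2d^2T.$$
For a box within distance $2r$ of $\mathcal B$, the initial value of $\Phi$ is at most $1+2r$. The final value counts the ballots that contain the winner, and is at most $e(1+2r+2d^2Tk)$. Adding $2r$ bounds the count in $\mathcal B$ itself, and the total is less than $\ell$.

*Few winners.* Fix $w$. Changing one $n_\gamma$ by one changes at most one $f_i$. So a box within distance $2r$ of $\mathcal B$ has at most $2r$ altered committees. Its next block is determined by which committees these are and which bits they choose. This leaves at most $(2d+1)^{2r}$ possibilities. The number of winners is therefore at most
$$(2d+1)^{2rk}\le Q^{42r\log_2(2d+1)/d}.$$
Since $Q$ is a fixed power of $\ell$, this is at most $\sqrt\ell$ when $d$ is large enough. ∎

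### 4.4 Captains

Let $F$ be a real function on positions, and put $\alpha_s=\sum_{k=0}^{24}s^kA^{k+1}$. For a set $H$ of $s\ge1$ bidders, let $\xi$ be the fractional part of $\alpha_s\sum_{i\in H}F(i)$. The *$F$-captain* of $H$ is its $(\lfloor s\xi\rfloor+1)$-th member by position.

**Lemma 4.7.** *Let $F$ be nondecreasing, let $P$ be a set of at most $2R$ bidders, and fix at most $25$ subsets $H\subseteq P$ of distinct sizes, each at most $h+1$. Every interval of length $1/8$ contains an interval $J$ of length $\zeta$, disjoint from $F(P)$, with the following property. If $F(j)\in J$ and $\|F'-F\|_\infty\le2\zeta$, then $j$ is the $F'$-captain of each $H+j$.*

The proof is in Appendix A.

## 5 Our Construction

### 5.1 Voters and Pins

Let $f$ be a monotone subadditive function on sets of bidders. Its *atoms at threshold $\theta$* are the minimal dyadic intervals $u$ with $f(u)\ge\theta$. Atoms are disjoint, and adding or deleting a bidder affects only atoms that contain him.

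If every single bidder has $f<\theta\le f(N)$, there are at least $f(N)/((\ell+2)\theta)$ atoms. Indeed, each atom has $f<2\theta$. The remaining positions are covered by at most $\ell$ intervals per atom, each with $f<\theta$.

For a set $I$ and a scale $y$, there are three kinds of *voters*.

1. Each of the top $h$ bidders of $I$. His pack is the set of items that Lemma 4.2 gives for $T=M$.
2. Each atom, at threshold $s_1$, of the function that counts representatives of $I$. Its pack consists of the pairs $(i,e_i)$ of those representatives.
3. For each scale $\theta$ within $K^{200}$ of $y$, the *$\theta$-voters of $I$*. These are the $Q$ leftmost atoms of $u\mapsto\mathrm{LP}(u\cap L(I))$ at threshold $\theta$, or all of them if there are fewer. Such a voter applies Lemma 4.3 to $u\cap L(I)$ and obtains a set of bidder–item pairs. Its packs are the restrictions of this set to those dyadic intervals that hold at least a $1/Q^2$ fraction of it.

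Voters of the second kind use precision level $1$, and the others use level $2$. A voter's ballot lists the seeds that are not good for one of its packs, ignoring packs that are not sufficiently spread. There are at most $Q^2$ voters with at most $Q^3$ packs each. So the ballots have total size at most $Q^{20}$.

The box $\mathrm{full}(I,y)$ holds all these ballots. The box $\mathrm{quiet}(I,y)$ omits the voters of the second kind, and those of the first kind with $x_i\ge K^4y$.

The *pins* of $(I,y)$ form a multiset of positions, numbered from left to right. They are the top $h+1$ of $I$, the representatives of $I$, and the left endpoints of the $\theta$-voters for all scales $\theta$ within $K^{300}$ of $y$. There are at most $602Q$ pins.

**Lemma 5.1.** *There are absolute constants $c\ge1000$ and $r\ge3c$ such that:*

1. *Deleting at most two bidders from $I$ moves each box, and the multiset of pins, by distance at most $c$.*
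2. *Deleting a dyadic interval that contains at most $5c$ pins of $(I,y)$ moves each box at a scale within $K^{100}$ of $y$ by distance at most $r-3c$.*

*Proof.* One deletion changes the top $h$, the top $h+1$, the representatives and $L(I)$ by at most two members each. Each such change affects at most one old atom and one new atom per threshold. There are constantly many thresholds, and keeping only the first $Q$ atoms at most doubles the number of changes. This proves part 1.

For part 2, let $u$ be the interval. The top $h$ and the representatives change by $O(c)$ members. The set $L(I)$ loses its members in $u$ and at most $5c$ others. At most $5c$ of the relevant $\theta$-voters lie inside $u$, and at most one per threshold contains $u$, before or after the deletion. So $O(c)$ voters change per threshold. ∎

We fix the election rule of Lemma 4.6 for this $r$, and then the seeds of Lemma 4.4.

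We also measure positions by the voters to their left:
$$F_I(j)=\sum_{\text{scales }\theta}\max\Big\{0,\,1-\Big|\log_K\frac{\theta}{K^{48}W(I)}\Big|\Big\}\cdot\frac{\#\{\theta\text{-voters of }I\text{ entirely left of }j\}}{Q}.$$
The weights sum to one, and $F_I$ depends only on $L(I)$.

**Observation 5.2.** *Suppose $x^{(h+1)}\le K^{22}W$. Then every scale of positive weight in $F_N$ has $Q$ voters, and deleting at most two bidders from $N$ changes $F_N$ by at most $\zeta$.*

*Proof.* Such a scale lies in $[K^{47}W,K^{49}W]$, so it has at least $K/(\ell+2)$ atoms. The deletions change the weights by $O(K^{-28})$ and each count by $O(1)$. Finally, $1/Q=\zeta/A$. ∎

Let $H=\{i:x_i\ge K^2Y\}$. *The captain* is the $F_N$-captain of $H$, if $H$ is nonempty. The profile is *crowded* if $|H|\ge h_2$. Bidder $i$ is *eager* if $\sigma_i\ge Y_i/K^9$.

In the view of $j$, the set $H$, the captain, crowdedness and the eagerness of other bidders do not depend on $v_j$. If $j\in H$, his view of the first three is correct. If moreover the profile is not crowded, then $j$ is in the top $h-1$, so his view of every $Y_i$ is correct too.

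### 5.2 The Menus

Fix a bidder $j$. Let $g$ be the $\sigma$-highest bidder of $N_j$, and let $U=N_j-g$. The *protected items* are the favorites of the two $\sigma$-highest bidders of $N_j$. We say that $j$ is *$y$-calm* if
$$\nu(N_j)<\max\{K^{10}y,\ K^{20}\sigma'(N_j)\}.$$
His menu has five parts. Every offer is major, except those from minor markets.

#### The grand offer

Bidder $j$ is offered $M$. The price is the maximum of $K^{10}Y_j$, $K^{20}\sigma_g$, and his entry price over the top bidder of $N_j$ in the $x$-ranking.

#### Cell offers

Call $j$ *quiet* if $\nu(N_j)<K^{10}Y_j$ and, in his view, the profile is not crowded and no other bidder is eager. The *queue* starts with the captain and continues by position.

- If $j$ is quiet, take the winner of $\mathrm{quiet}(N,Y_j)$ in his view. He is offered any one of its cells at price $K^4Y_j$, unless a bidder ahead of him in his view of the queue values one of these cells at $K^4Y_j$ or more.
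- If $j$ is not quiet, he gets an offer only if he is $Y_j$-calm and is the captain in his view. Take the winner of $\mathrm{full}(N_j,y)$, where $y$ is the least scale at least $Z(N_j)$. He is offered any one of its cells, minus the protected items, at price $\max\{K^5Y_j,\sigma_g\}$.

At most two items are removed, so his pick lies in one of his three best cells, with ties broken by cell number.

#### Star offers

These are made only if $j$ is $0$-calm. Consider each scale $y$ within $K^{22}$ of $Z(N_j)$, and each $\lambda\in\mathrm{Ball}_c(\mathrm{full}(N_j,y))$ under which $j$ has a star slot. The *list* is the union of $\mathrm{Ball}_{3c}(\mathrm{full}(N_j,y'))$ over scales $y'$ within $K^{100}$ of $y$.

Bidder $j$ gets a separate offer for each unprotected item $e$ such that:

- $e$ has his slot under $\lambda$, and no slot under any other listed seed;
- under no listed seed is $e$ in one of the three best cells of a bidder in the top $h$ of $N_j$.

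The price is the least grid value that is at least $\max\{Y_j/K^9,Z(N_j)/K^{22}\}$ and with which $j$ outranks, in rounded value for $e$, all other bidders who have his slot under $\lambda$.

#### Market offers

A *market* is a tuple $(\lambda,y,u,\rho,t,q,z)$ consisting of:

- a seed $\lambda$, a scale $y$, a dyadic interval $u$ and an index $\rho\le602Q$;
- powers of two $t\in[y/(mK^{25}),y]$ and $q\in[1,2m]$, the price and the bundle size;
- a parameter $z$ that is $0$, $\infty$, or a scale within $K^{100}$ of $y$.

The market is *minor* if $z=0$. Its slot is a fixed injective function of
$$(\log_Ky\bmod100,\ \ |u|,\ \ \text{whether }u\text{ is a left child},\ \ \rho,\ \ t/y,\ \ q,\ \ z/y).$$
There are $O(Q\ell^3)\le Q^2$ such tuples.

**Admission.** A bidder $j\in u$ is *admitted* if he meets (A1)–(A3) and the further conditions for the type of the market.

- **(A1)** $Z(U)\le y\le K^2Z(U)$ and $\lambda\in\mathrm{Ball}_c(\mathrm{full}(U,y))$.
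- **(A2)** The interval $u$ contains at most $5c$ pins of $(U,y)$, and its parent contains the pins numbered $\rho-c,\dots,\rho+c$.
- **(A3)** The two $\sigma$-highest bidders of $N_j$ lie outside $u$.

For a major market, put
$$Y_j(t)=\begin{cases}Y_j&\text{if }t>Y_j,\\ \max\{W(N_j),\min\{t,x^{(h)}(N_j)\}\}&\text{otherwise.}\end{cases}$$
If $x_j\ge t$, then $Y_j(t)\le Y$. The further conditions are:

- **(B1)** Bidder $j$ is $Y_j(t)$-calm, and $\min\{t,Z(U)\}\ge Z(N_j)/K^{22}$.
- **(B2)** If $z<\infty$, then $z\le K^4Y_j(t)$ and every other bidder in $u$ has $x_i<z$. If $z=\infty$, then $t\ge K^2Y_j$ and, in the view of $j$, the profile is crowded and the captain lies outside $u$.

For a minor market the further conditions are:

- **(M1)** $\nu(N_j)<\max\{K^7\Psi(N_j),K^{20}\sigma'(N_j)\}$.
- **(M2)** $\sigma_g\le(1+\eta)^{5}\Psi(U)$ if $e_g$ is new for $U$, and $\sigma_g\le\Psi(U)$ otherwise.
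- **(M3)** The fractional part of $F_U(j)-F_U(g)$ lies in $(0,1/2)$.
- **(M4)** For every scale $y'\ge Y(U)$ and every $F'$ with $\|F'-F_U\|_\infty\le\zeta$, bidder $j$ is the $F'$-captain of $\{j\}\cup\{i\in N_j:x_i\ge K^2y'\}$.
- **(M5)** For every scale $y'\in[Z(U),K^2Z(U)]$, every dyadic interval that contains both $j$ and a representative or top-$(h+1)$ bidder of $U$ contains more than $5c$ pins of $(U,y')$.

**The sale.** For an admitted bidder $j$, put $O=U\setminus u$. The *list* is the union, over scales $y'$ within $K^{100}$ of $y$, of $\mathrm{Ball}_r(\mathrm{full}(O,y'))$ and, when $K^4y'\ge z$, of $\mathrm{Ball}_r(\mathrm{quiet}(O,y'))$. Call $g$ *wide* if $x_g\ge K\max\{\sigma_g,x^{(h+1)}(O)\}$.

The *stock* consists of the items that have the market's slot under $\lambda$ and no slot under any other listed seed, with the following removed:

- the protected items;
- the three best cells, under each listed seed, of each bidder in the top $h$ of $O$;
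- the same cells for $g$, if the market is major or $g$ is wide;
- the favorites of the representatives of $O$, if the market is minor.

In a major market every bidder in $u$ is a *customer*. In a minor market the customers are the bidders in $u$ who have the market's slot under $\lambda$ and no slot under any other listed seed.

Process the customers by position, whether or not they are admitted. Each picks his best bundle of at most $q$ unreserved items of the stock, and *reserves* it if it is worth at least $t$. If $j$ is a customer, the bundles available at his turn form an offer to him at price $t$.

#### Single-item offers

Both of these offers let $j$ take any one item, so his pick is $e_j$. A price $p$ is *legal* for $j$ if $p\ge Y_j/K^9$ and $K^{20}p>\nu(N_j)$. Let $[e,p]$ be the valuation that gives value $p$ to the sets containing $e$, and $0$ to all others. Let $p_j$ be the entry price of $j$ over $g$ in the $\sigma$-ranking.

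- **Main offer.** Put $p_j^+=p_j$ if $j$ has every minor offer that he would have were $v_g$ replaced by $[e_g,\sigma_g]$. Otherwise let $p_j^+$ be the next grid point above $p_j$. The price is the least legal grid point that is at least $p_j^+$.
- **Fallback offer.** Its price $p$ is the grid point just below $p_j$. Consider the profile in which $v_j$ is replaced by $[e_g,p]$. The offer is made if $p$ is legal and, in that profile, $j$ is second in the $\sigma$-ranking and $g$ has a minor offer of utility greater than $v_g(\{e_g\})-\sigma_g$.

Minor offers do not refer to single-item offers, so this definition is not circular.

### 5.3 Truthfulness and Communication

No part of the menu of $j$ uses $v_j$. Truthfulness therefore follows once we show that purchases are disjoint, which we do in Section 5.4.

The menus involve the true profile and $O(|N|)$ modified profiles. In each, they refer to polynomially many sets of bidders, scales and markets. For each of these the seller needs polynomially many LP solutions, supported sets, cell values and picks. She computes ballots and balls without communication. The total is $\mathrm{poly}(m,n,B)$ bits.

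### 5.4 The Purchases Are Disjoint

From now on, $\tau$ is the top bidder, and $a,b$ are the first and second bidders in the $\sigma$-ranking. Bidder $\tau$ affords the grand offer exactly when $\nu\ge\max\{K^{10}Y,K^{20}\sigma'\}$. No other bidder ever affords it.

**Lemma 5.3.** *Suppose $j$ has a minor offer. Then $\sigma_g\le3W(U)$, $Z(N_j)\le K^{22}W(U)$, and $j$ is $W(U)$-calm. If also $j\in H$, then $j$ is the captain.*

*Proof.* By (M2), $\sigma_g\le2W(U)+2\nu(N_j)/K^{21}$. By (M1) and Observation 4.1, either $\nu(N_j)<2K^7W(U)$ or $\nu(N_j)<K^{20}\sigma'(N_j)\le K^{20}\sigma_g$. In both cases $j$ is $W(U)$-calm and $\nu(N_j)\le3K^{20}W(U)$. The two inequalities follow.

Since $x^{(h+1)}\le\nu(N_j)$, Observation 5.2 gives $\|F_N-F_U\|_\infty\le\zeta$. Now apply (M4) with $y'=Y$. ∎

**Lemma 5.4.** *Suppose the grand price of $\tau$ exceeds $\nu/2$. Then:*

1. *$Z(N_j)\ge Z/K^{21}$ for all $j$.*
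2. *The scale of every star offer, market offer and affordable cell offer is within $K^{45}$ of $Z$.*
3. *The list of every star or market offer contains $\mathrm{Ball}_{2c}(\mathrm{full}(N,y'))$ for all scales $y'$ within $K^{45}$ of $Z$. In particular, it contains the seed of every star offer, market offer and non-quiet cell offer.*

*Proof.* For $j\ne\tau$ we have $Z(N_j)\ge Z/2$. The grand price of $\tau$ is at most $K^{20}Z(N_\tau)$, and $W\le2Z(N_\tau)$. This proves part 1.

For markets, part 2 follows from (A1) together with (B1) or Lemma 5.3. An affordable quiet offer has scale $Y$, and $Z(N_j)/K^{10}\le Y\le KZ$. The other cases are immediate.

For part 3, Lemma 5.1 and (A2) put the boxes of $O$ within distance $r-2c$ of those of $N$. The boxes of $U$ and of $N_j$ are within distance $c$ of those of $N$. ∎

**Lemma 5.5.** *Different bidders buy disjoint bundles.*

*Proof.* Suppose $j\ne\tau$ affords an offer. Then either he is $y$-calm for some $y\le Y$, or he affords a legal single-item price and so $K^{20}\sigma_j>\nu$. Either way, $\tau$ does not afford the grand offer. So whenever two bidders buy, neither buys the grand offer, and Lemma 5.4 applies. We go through the possible pairs of purchases.

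*Two cell offers.* Both buyers are in $H$, so they agree on $Y$ and on the queue. The later one is not the captain, so he is quiet and uses the true winner of $\mathrm{quiet}(N,Y)$. The earlier one is quiet too, or has $x_i\ge K^5Y$. In both cases he values some cell of that seed at $K^4Y$ or more, by subadditivity and $D\le K$. So the later bidder has no offer.

*Two single-item offers.* Only $a$ can afford a main offer, and only $a$ and $b$ can afford fallback offers. A fallback offer to one of them requires the other to satisfy (M3) with $U=N-a-b$. So they do not both have one.

Suppose then that $b$ buys his fallback offer and $e_b=e_a$. Its price is $\sigma_b$, which forces $p_a=\sigma_a$. The modified profile in this offer is the one that defines $p_a^+$. If $p_a^+>p_a$, then $a$ cannot afford his main offer. Otherwise he has a minor offer that he strictly prefers to it.

*A single-item offer and any other offer.* The single-item buyer is $a$ or $b$, so his item is protected in the other buyer's menu. He is also eager, so a cell buyer is not quiet and avoids the protected items.

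*Two star or market offers.* If the seeds differ, each is on the other's list. If only the slots differ, the items differ. Within one star slot of one seed, at most one bidder affords any given item.

Suppose two market offers share a seed and a slot. By Lemma 5.4 they have the same $y$, and hence the same $\rho,t,q,z$. By (A2) and Lemma 5.1, both parent intervals contain pin number $\rho$ of $(N,y)$. So the intervals are equal too. By (A3), neither buyer is $a$ or $b$. They therefore have the same $g$, $O$, stock and customers, and the later buyer avoids the bundle reserved by the earlier one.

*A cell buyer $i$ and a star buyer $j$.* Here $j$ is eager, so $i$ is not quiet and his seed is listed. He is in the top $h$ of $N_j$, so his three best cells are excluded.

*A cell buyer $i$ and a market buyer $j$.* If $z=\infty$, the profile is crowded. Then $i$ is not quiet, so he is the captain and lies outside $u$. If $z<\infty$, then $z\le K^4Y\le x_i$, so the winner of $\mathrm{quiet}(N,Y)$ is listed whenever $i$ is quiet. Again $i\notin u$, by (B2) in a major market and by (A2), (A3) and (M5) in a minor one.

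Thus the seed of $i$ is listed, and $i$ is either $g$ or in the top $h$ of $O$. If $i=g$ and the market is minor, then $x_g\ge K^4Y$ and $\sigma_g\le3Y$, so $g$ is wide. In every case the three best cells of $i$ are removed from the stock. ∎

## 6 The Proof of Theorem 2.1

We show that the welfare, including that of the dummies, is at least $Z/K^{46}$. The dummies contribute at most $2h\cdot2^{-2\ell}$. So when $\mathsf{opt}\ge1$, the real bidders receive at least $\mathsf{opt}/(2K^{97})$, and the theorem follows.

**Assume for the rest of this section that the welfare is less than $Z/K^{46}$.** Then:

- **(O1)** No offer gives its bidder utility $Z/K^{46}$ or more.

The grand price of $\tau$ exceeds $\nu/2$, since otherwise $Z=\nu$ and (O1) fails. So Lemma 5.4 applies. By the definitions, every major offer to $j$ costs at least $Z(N_j)/K^{22}\ge Z/K^{43}$. Hence:

- **(O2)** Nobody buys a major offer. A bidder who affords one buys a minor offer of strictly greater utility.

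Put $X=\max\{Y,x^{(h)}\}$, so that $Y_j\le2KX$ for every $j$.

### 6.1 The Top Bidder Is Not Dominant

**Lemma 6.1.** $\nu<\max\{K^{10}Y,K^{20}\sigma'\}$.

*Proof.* Otherwise $Z=\nu$ and $\tau$ affords the grand offer. By (O2) and Lemma 5.3, he is the captain and is $Y$-calm. So he has a cell offer of price at most $\nu/K^5$.

If $\sigma_\tau\le\nu/8$, removing two items costs him at most $\nu/2$, so his pick from that offer is worth at least $\nu/(2D)$. If $\sigma_\tau>\nu/8$, his main single-item offer is worth more than $\nu/8$ and costs at most $4\nu/K^{19}$. Both cases contradict (O1). ∎

### 6.2 What the Elected Seed Would Sell

For a scale $y$, let $\mathcal Z(y,z)$ be the union, over scales $y'$ within $K^{100}$ of $y$, of $\mathrm{Ball}_{2r}(\mathrm{full}(N,y'))$ and, when $K^4y'\ge z$, of $\mathrm{Ball}_{2r}(\mathrm{quiet}(N,y'))$. It has at most $402\sqrt\ell\le\ell$ seeds.

A voter is *happy* if it votes in all these boxes and its ballot misses $\mathcal Z(y,z)$. By Lemma 4.6, all but $\ell^2$ of the voters that vote in all these boxes are happy.

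**Lemma 6.2.** *Suppose $\nu<K^{20}\sigma'$, and let $p\ge\max\{X/K^7,Z/K^{22}\}$ be a grid point. Then fewer than $R$ representatives of $N$ have $\sigma_i\ge p$.*

*Proof.* Suppose all $R$ do. Let $y$ be the least scale at least $Z$, and let $\lambda$ win $\mathrm{full}(N,y)$. There are more than $\ell^2$ voters of the second kind, so one of them is happy for $\mathcal Z(y,\infty)$.

Choose a star slot that $\lambda$ gives to none of $a,b,\tau$. Apply Corollary 4.5, discarding $e_a$, $e_b$ and the three best cells of each top-$(h+1)$ bidder under each seed of $\mathcal Z(y,\infty)$. Some pair $(i,e)$ survives.

Let $j$ be the bidder in this slot who ranks highest for $e$. He is $0$-calm, and his list lies in $\mathcal Z(y,\infty)$. So he is offered $e$. He affords it, since his rounded value for $e$ is at least $p$.

By Lemma 5.4, $\lambda$ would be on the list of any minor offer to $j$. As $j$ has a star slot under $\lambda$, he is a customer in no such market. This contradicts (O2). ∎

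For the next two lemmas, let $y$ be the least scale at least $Z(N-a)$, and let $\lambda$ win $\mathrm{full}(N,y)$. A *district* is a maximal dyadic interval with at most $4c$ pins of $(N,y)$. The districts partition the positions, and there are at most $Q^2$ of them.

Let $u$ be a district that contains neither $a$, nor $b$, nor the top bidder of $N-a$. Its parent contains pins numbered $\rho-2c,\dots,\rho+2c$ for some $\rho$. For this $\rho$, every $j\in u$ satisfies (A1)–(A3), by Lemma 5.1 and $Z(U)\ge Z(N-a)/2$. The list of a market $(\lambda,y,u,\rho,t,q,z)$ is contained in $\mathcal Z(y,z)$.

**Lemma 6.3.** *Suppose $\sigma_a<X/K^5$. Then the profile is not crowded. Moreover, $x^{(h)}<Y/K$ or $\nu\ge\max\{K^8Y,K^{20}\sigma'\}$.*

*Proof.* By Lemma 6.1, $Z\le K^{15}X$. If the conclusion fails, one row of the following table applies.

| Case | Ranks $(h',h'']$ | $z$ |
|---|---|---|
| crowded, and $x^{(h_1)}\ge K^3Y$ | $(0,h_1]$ | $\infty$ |
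| crowded, and $x^{(h_1)}<K^3Y$ | $(h_1,h_2]$ | $K^4Y$ |
| not crowded, $x^{(h)}\ge Y/K$, and $\nu<\max\{K^8Y,K^{20}\sigma'\}$ | $(h_2,h]$ | $K^2Y$ |

Put $x=x^{(h'')}$, so that $x\ge X/K$. Let $t$ be the power of two in $[x/K,2x/K)$.

Every bidder below rank $h'$ has $x_i<z$. So the bidders with ranks in $(h',h'']$ vote in all the boxes of $\mathcal Z(y,z)$. Choose a happy one, $i$, whose district $u$ contains none of the top $h'$, the top two, $a$, $b$, or the captain. This rules out at most $\ell^2+4c(h'+5)<h''-h'$ candidates.

Consider the major market on $u$ with price $t$, parameter $z$ and $q\ge m$. We check that every $j\in u$ with $x_j\ge t$ is admitted. We have $\nu(N_j)=\nu$, $\sigma'(N_j)=\sigma'$ and $\min\{t,Z(U)\}\ge Z/K^{17}$.

- In the first row $t\ge K^2Y$, and in the second $t\ge KY$. So $Y_j(t)=Y_j=Y$, and Lemma 6.1 gives calmness.
- In the third row $t\ge Y/K^2$. Since $\max\{W,x^{(h+1)}\}>Y/K$, Observation 4.1 gives $Y_j(t)\ge Y/K^2$. Calmness follows from the assumption on $\nu$.

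Thus (B1) and (B2) hold.

We have $x_i\ge K^4\sigma_i$, and the supporting price of $i$ is at most $\sigma_i$. So his pack has at least $K$ items. By Corollary 4.5, he values the stock at $p_2^2x_i/(8\ell)\ge2t$ or more.

If nobody reserves before him, his offer has utility at least $t$, contradicting (O1). Otherwise the first bidder to reserve affords a major offer. He fails (M5), because $u$ contains both him and $i$. This contradicts (O2). ∎

Call a bidder *ordinary* if he is not $a$ and is neither a representative nor in the top $h+1$ of $N-a$. An ordinary bidder $j$ has $g=a$, $\nu(N_j)=\nu$ and $\sigma'(N_j)=\sigma'$. Deleting him from $N$ or from $N-a$ leaves the representatives unchanged and lowers $\Psi$ by at most $2x^{(h+1)}/K^{50}$.

**Lemma 6.4.** *If $\nu\le K^{22}W$, then some ordinary bidder violates (M1) or (M2).*

*Proof.* Suppose not. We find a minor market whose revenue is too large.

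Let $P$ be the set of bidders who are not ordinary. Consider the sets $\{i:x_i\ge K^2y'\}$ for scales $y'\ge\max\{W/2,x^{(h+1)}(N-a)\}$. They are nested subsets of $P$ of size at most $h+1$, and at most $25$ of them are distinct. Apply Lemma 4.7 to these sets and to $F_N$, inside a subinterval of $[0,1]$ that lies in $F_N(a)+[1/8,3/8]$ modulo one. By Observation 5.2, every bidder $j$ with $F_N(j)\in J$ is ordinary and satisfies (M1)–(M4).

The function $F_N$ climbs from $0$ to at least $1-1/Q$ in steps of at most $1/Q$. So for some scale $\theta\in[K^{47}W,K^{49}W]$, the positions that it maps into $J$ contain at least $A/3$ whole $\theta$-voters of $N$. Choose one in the middle third that is happy for $\mathcal Z(y,0)$.

Let $\pi,s,q_0$ be its parameters from Lemma 4.3. Since $\pi q_0\le2\nu$, we have $s\ge K$. Some district $u$ contains $s'\ge s/Q^2\ge s_2$ of these $s$ bidders.

The district has at most $4c$ pins, so it lies among the positions mapped into $J$. It is separated from every member of $P$ by at least $A/10$ of the $\theta$-voters. Hence all its bidders satisfy (M5) as well. They are all admitted to the minor market on $u$ with $q=\max\{1,q_0/K\}$ and $t=\pi q$. This price is in range, because $\theta/(\ell^4m)\le t\le x^{(h+1)}\le y$.

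By Corollary 4.5, at least $p_2^2s'q_0/2$ pairs of the pack consist of a customer and an item in stock. Suppose $\kappa$ customers reserve. A customer who does not reserve has fewer than $q$ of his paired items left in stock. Therefore
$$p_2^2s'q_0/2\le\kappa q+\kappa q_0+s'(q-1)\le2\kappa q_0+s'q_0/K,$$
and so $\kappa\ge p_2^2s'/8$.

By Lemma 5.4, the slots of a customer rule out any other minor offer. By (O2), all $\kappa$ reserving customers buy in this market. They pay $\kappa t\ge\theta/K^2\ge Z$ in total, which contradicts our assumption on the welfare. ∎

### 6.3 When No Single Item Is Valuable

**Lemma 6.5.** $\sigma_a\ge X/K^5$.

*Proof.* Suppose not, so that Lemma 6.3 applies. We first claim that
$$\nu\ge\max\{K^6Y/2,\ K^{20}\sigma'\},\quad\text{and every }i\ne\tau\text{ with }x_i\ge K^4Y\text{ violates (M1).}\tag{1}$$

If $\nu\ge\max\{K^8Y,K^{20}\sigma'\}$, this follows from $\Psi\le Y+\nu/K^{21}$.

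Otherwise $x^{(h)}<Y/K$. Then $X=Y$, $W>Y/K$ and $\nu\le K^{16}W$. Every ordinary bidder satisfies (M2), since $\sigma_a<Y/K^5$. By Lemma 6.4, some ordinary $j$ has $\nu\ge\max\{K^7\Psi(N_j),K^{20}\sigma'\}$. This gives the bound on $\nu$. For $i$ as in (1),
$$\Psi(N_i)\le\Psi-K^{-22}(x_i-Y)\le\Psi-2Y/K^{50}\le\Psi(N_j),$$
so $i$ violates (M1) too. This proves (1).

By (1) and Lemma 6.1, we have $Z=\nu<K^{10}Y$ and $\sigma'<Y/K^{10}$. Since $Y_i\ge Y/K$, no bidder other than $\tau$ is eager. So $\tau$ is quiet. He values some cell of the winner of $\mathrm{quiet}(N,Y)$ at $\nu/D\ge K^5Y$ or more. By (O1), he does not receive the cell offer. In particular, he is not the captain.

If $\tau$ is eager, he affords his main single-item offer, whose price is $Y/K^9$. Then (O2) and Lemma 5.3 make him the captain, a contradiction.

So nobody is eager, and every bidder with $x_i\ge K^4Y$ is quiet. The first bidder in the queue who values a cell at $K^4Y$ or more receives the cell offer and affords it. He is not $\tau$, so by (1) he has no minor offer. This contradicts (O2). ∎

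### 6.4 When Some Single Item Is Valuable

By Lemmas 6.1 and 6.5,
$$\nu<K^{20}\sigma_a,\qquad Z\le K^{20}\sigma_a,\qquad W\le Y\le K^5\sigma_a,\qquad Y_j\le2K^6\sigma_a\ \text{ for all }j.\tag{2}$$
In particular, the price $\sigma_a$ is legal for $a$. One grid step below $\sigma_a$ is worth at least $\eta\sigma_a/2>Z/K^{46}$. So by (O1), the main offer to $a$ costs at least $\sigma_a$.

From here on $U=N-a-b$. Let $\mathcal P_e$ be the profile in which $v_b$ is replaced by $[e,\sigma_b]$. We will show that $b$ affords his fallback offer and has no minor offer.

**Step 1: $b$ has no minor offer.** Suppose $a$ has no minor offer in the true profile and none in $\mathcal P_{e_b}$. Then $p_a^+=p_a\le\sigma_a$, so he affords his main offer, contradicting (O2).

Hence $a$ has a minor offer in one of these two profiles. Both have the same $U$. So (M3) fails for $b$, and Lemma 5.3 gives
$$\sigma_b\le3W(U).\tag{3}$$

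**Step 2: $a$ and $b$ nearly tie.** Suppose $p_a^+<\sigma_a$. Then the main price is exactly $\sigma_a$, and the grid point $p\ge\sigma_b$ just below it is not legal. By (2), this means $\nu(N_a)\ge K^{20}p$. But $K^{20}p$ is at least $K^{20}\sigma'(N_a)$, and by (2) it exceeds $K^7\Psi(N_a)$. So $a$ violates (M1), contradicting (O2). Therefore
$$\sigma_a\le p_a^+\le(1+\eta)^2\sigma_b.\tag{4}$$
Since $\sigma'\ge\sigma_b$, Lemma 6.1 now gives $\nu<K^{20}\sigma'$.

**Step 3: $b$ adds little to the potential.** By (2)–(4), $\nu\le K^{22}W$. Every ordinary bidder satisfies (M1). By Lemma 6.4, one of them violates (M2).

Let $\chi_a=1$ if $e_a$ is new for $N-a$, and $\chi_a=0$ otherwise. Define $\chi_b$ likewise for $e_b$ and $U$. Deleting an ordinary bidder lowers $\Psi(N-a)$ by at most $4\sigma_b/K^{30}$. Using (4), and then (M2) for $a$ from Step 1, we get
$$(1+\eta)^{5\chi_a}\,\Psi(N-a)<(1+\eta)^3\sigma_b\le(1+\eta)^{3+5\chi_b}\,\Psi(U).\tag{5}$$
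In particular,
$$\Psi(N-a)-\Psi(U)\le9\eta\sigma_b<\sigma_b/(2K^{22}).$$
This has three consequences.

First, $x_b<K\max\{\sigma_b,x^{(h+1)}(U)\}$. Otherwise adding $b$ to $U$ would raise the sum of the top $h+1$ values by at least $\sigma_b$. With (2)–(4), this gives
$$x_b<3K\,Y(U)<K^7W(U)<K^{20}\sigma_b.\tag{6}$$

Second, $e_b$ is not new for $U$. By Lemma 6.2 with $p=\sigma_b/2$ and monotonicity, fewer than $R$ representatives of $U$ have $\sigma_i\ge\sigma_b/2$. So if $e_b$ were new, adding $b$ would raise the sum over representatives by at least $\sigma_b/2$.

Third, $e_a$ is not new for $U$. Since $\chi_b=0$ and $\Psi$ is monotone, (5) forces $\chi_a=0$. Also because $\chi_b=0$, the representatives of $N-a$ and of $U$ have the same set of favorites.

**Step 4: $a$ has the same minor offers in the true profile, in $\mathcal P_{e_b}$ and in $\mathcal P_{e_a}$.** The bounds on $x_b$ from Step 3 hold in all three profiles.

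Conditions (A1)–(A3), (M3) and (M5) use only $U$ and the positions of $a$ and $b$. Condition (M2) is the same in all three, because neither item is new for $U$. Condition (M4) is the same, because by (6) bidder $b$ belongs to none of its sets.

Condition (M1) is equivalent, in each of the three profiles, to
$$\nu(U)<K^{20}\sigma_b.\tag{7}$$
Indeed, if $b$ is the top bidder of $N_a$, then (M1) and (7) both hold by (6). Otherwise $\nu(N_a)=\nu(U)$, $\sigma'(N_a)=\sigma_b$ and $K^7\Psi(N_a)<K^{20}\sigma_b$.

Now take a minor market to which $a$ is admitted. By (A2) and (M5), the set $O$ has the same representatives and the same top $h+1$ as $U$. So $b$ is not wide, and both $e_a$ and $e_b$ are removed from the stock whichever of them is protected. The stock and the customers are therefore the same in all three profiles.

**Step 5: the fallback offer.** By Steps 1 and 4, bidder $a$ has a minor offer, so (7) holds. Step 4 also gives $p_a^+=p_a$, and then (4) gives $p_a=\sigma_a$. Thus $a$ affords his main offer at price $\sigma_a$. By (O2), he has a minor offer of utility greater than $v_a(\{e_a\})-\sigma_a$. By Step 4, he has it in $\mathcal P_{e_a}$ as well.

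The equality $p_a=\sigma_a$ means that $\sigma_b$ is the grid point just below $p_b$. We check that this price is legal for $b$. By (2) and (4), $Y_b/K^9\le\sigma_b$. Also $\nu<K^{20}\sigma_b$: if $a=\tau$ this is the bound $\nu<K^{20}\sigma'$, and otherwise it follows from (6) and (7).

So $b$ receives the fallback offer at price $\sigma_b$ and affords it. He has no minor offer, which contradicts (O2). Hence the welfare is at least $Z/K^{46}$, and Theorem 2.1 is proved. ∎

## References

- [AFG+11] G. Aggarwal, A. Fiat, A. Goldberg, J. Hartline, N. Immorlica, M. Sudan. Derandomization of auctions. *Games and Economic Behavior*, 2011.
- [AKS21] S. Assadi, T. Kesselheim, S. Singla. Improved truthful mechanisms for subadditive combinatorial auctions: Breaking the logarithmic barrier. SODA 2021.
- [AKSW20] S. Assadi, H. Khandeparkar, R. Saxena, S. M. Weinberg. Separating the communication complexity of truthful and non-truthful combinatorial auctions. STOC 2020.
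- [BN09] L. Blumrosen, N. Nisan. On the computational power of demand queries. *SIAM J. Comput.*, 2009.
- [DNS05] S. Dobzinski, N. Nisan, M. Schapira. Approximation algorithms for combinatorial auctions with complement-free bidders. STOC 2005.
- [DNS06] S. Dobzinski, N. Nisan, M. Schapira. Truthful randomized mechanisms for combinatorial auctions. STOC 2006.
- [Dob07] S. Dobzinski. Two randomized mechanisms for combinatorial auctions. APPROX 2007.
- [Dob16] S. Dobzinski. Computational efficiency requires simple taxation. FOCS 2016.
- [DRV22] S. Dobzinski, S. Ron, J. Vondrák. On the hardness of dominant strategy mechanism design. STOC 2022.
- [DV16] S. Dobzinski, J. Vondrák. Impossibility results for truthful combinatorial auctions with submodular valuations. *J. ACM*, 2016.
- [Fei09] U. Feige. On maximizing welfare when utility functions are subadditive. *SIAM J. Comput.*, 2009.
- [GH03] A. Goldberg, J. Hartline. Competitiveness via consensus. SODA 2003.
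- [MV16] M. Mirzakhani, J. Vondrák. Sperner's colorings and optimal partitioning of the simplex. arXiv:1611.08339.
- [NS06] N. Nisan, I. Segal. The communication requirements of efficient allocations and supporting prices. *J. Economic Theory*, 2006.
- [Qiu26] F. Qiu. The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773.
- [QW24] F. Qiu, S. M. Weinberg. Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. STOC 2024.
- [RS26] A. Rubinstein, S. Singla. Improved combinatorial auctions with and without samples. arXiv:2610.17517.
- [RTWZ24] S. Ron, C. Thomas, S. M. Weinberg, Q. Zhang. Communication separations for truthful auctions: Breaking the two-player barrier. arXiv:2409.08241.
- [Zuc97] D. Zuckerman. Randomness-optimal oblivious sampling. *Random Structures & Algorithms*, 1997.

## A Omitted Proofs

**Proof of Lemma 4.2.** Let $V=v_i(T)$. Let $f(\pi)=\max_{S\subseteq T}(v_i(S)-\pi|S|)$, attained at $S_\pi$. Then $f(\pi)\ge V/2$ for $\pi\le V/(2m)$, and $f(\pi)=0$ for $\pi\ge V$. Also $f(\pi)-f(2\pi)\le\pi|S_\pi|$. Summing over at most $2\ell$ powers of two gives one with $\pi|S_\pi|\ge V/(4\ell)$.

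For $S'\subseteq S_\pi$, subadditivity and optimality give
$$v_i(S')\ge v_i(S_\pi)-v_i(S_\pi\setminus S')\ge\pi|S'|.\qquad∎$$

**Proof of Lemma 4.3.** Solve the LP, and ask the bidders to apply Lemma 4.2 to each set in its support. Let each bidder independently draw at most one of his supported sets, each with probability half its LP weight. He keeps the items that nobody else drew, and each item is kept with probability at least $1/2$. So some outcome has total supported value at least $\mathrm{LP}(I)/(16\ell)$. The seller finds one by exhaustive search.

Drop the sets with $\pi<\mathrm{LP}(I)/(32\ell m)$, and trim the sizes of the others to powers of two. At least $\mathrm{LP}(I)/(64\ell)$ remains. There are at most $2\ell$ possible prices and $\ell$ possible sizes. Keep the best combination. ∎

**Proof of Lemma 4.4.** Choose the seeds independently at random. Fix a precision level $(\varepsilon,s)$, and put $k=\ell/\varepsilon^2$. The total number of tests is polynomial in $\ell$.

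First consider a pack of $k$ pairwise disjoint tuples. Given the earlier seeds, a test of the next seed is passed independently by the $k$ tuples. By Hoeffding's inequality and a union bound, that seed fails to be $\varepsilon/2$-good with probability at most $\mathrm{poly}(\ell)\,e^{-\ell/2}\le e^{-\ell/3}$.

So $8k$ or more seeds fail with probability at most $(|\Lambda|e^{-\ell/3})^{8k}\le e^{-2\ell k}$. There are at most $2\cdot4^{\ell k}$ such packs. Hence some choice of $\Lambda$ has fewer than $8k$ failures on every one of them, at both precision levels.

Now take any $s$-spread pack and sample $k$ tuples independently. They are pairwise disjoint with probability at least $1-k^2/s=1-o(1)$. With probability $1-o(1)$, they also estimate every $w(E\cap E')$ and every $w(E')$ to within $\varepsilon/4$. Fix a sample with both properties. A seed that is $\varepsilon/2$-good for the sample is $\varepsilon$-good for the pack, and $8k\le Q^{15}$. ∎

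**Proof of Lemma 4.7.** Choose a subinterval $J_0$ of length $5/A$ that is disjoint from $F(P)$. Since $F$ is nondecreasing, all bidders $j$ with $F(j)\in J_0$ have the same place in $H+j$. So, with $s=|H|+1$, such a bidder is the $F'$-captain exactly when $\alpha_s\sum_{i\in H+j}F'(i)$ lies, modulo one, in a fixed interval of length $1/s$. Let $\mu_H$ be the midpoint of that interval.

The sizes $s$ are distinct. By polynomial interpolation there are reals $w_0,\dots,w_{24}$ with
$$\sum_{k=0}^{24}s^kw_k=\mu_H-\alpha_s\sum_{i\in H}F(i)\qquad\text{for every }H.$$

Start $\varphi$ at the left end of $J_0$. For $k=0,\dots,24$ in turn, increase it by less than $A^{-(k+1)}$ so that $A^{k+1}\varphi\equiv w_k$ modulo one. Later steps disturb this congruence by at most $2/A$.

Take $J=[\varphi,\varphi+\zeta]$, which lies in $J_0$. Since $\alpha_s\le A^{26}$, the distance of $\alpha_s\sum_{i\in H+j}F'(i)$ from $\mu_H$ modulo one is at most
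$$50(h+2)^{24}/A+3(h+2)A^{26}\zeta<1/(2s).\qquad∎$$
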